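# Area preserving solenoids and a Lax–Phillips theorem for hyperbolic rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove for hyperbolic rational maps an analogue of the spectral gap which, for Kleinian groups, comes from the self-adjointness of the Laplacian. For every $\varepsilon>0$ the zeta functions of the multipliers, taken together over all holonomy twists, have only finitely many poles in $\operatorname{Re}s\ge1+\varepsilon$. If the Julia set lies in a circle and the map is not a power map, the untwisted function has only finitely many poles in $\operatorname{Re}s\ge\frac12+\varepsilon$. When the dimension of the Julia set exceeds the relevant threshold, this gives a prime orbit theorem with an explicit error exponent. For Blaschke products the exponent is $3/4$.

We also prove that Faure's partial captivity condition, so far known for generic circle extensions of expanding circle maps, holds for every real analytic extension whose cocycle is not cohomologous to a constant.

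Both results come from counting crossings of projected unstable leaves of a solenoid. Mohammadpour, Przytycki and Rams used this count for thin transversal solenoids. We adapt it to area preserving solenoids, with tangencies allowed, and to all ergodic measures.

## 1. Introduction. Main results

Let $f$ be a hyperbolic rational map of degree $d\ge2$, with Julia set $J$ of Hausdorff dimension $\delta\in(0,2)$. Write $\lambda(O)$ for the multiplier of a cycle $O\subset J$. For $\ell\in\mathbb Z$ put
$$
\zeta(s,\ell)=\prod_O\Big(1-|\lambda(O)|^{-s}\big(\lambda(O)/|\lambda(O)|\big)^{\ell}\Big)^{-1}.
$$
The product converges for $\operatorname{Re}s>\delta$, and $1/\zeta$ extends holomorphically to $\operatorname{Re}s>\delta-1$, see Lemma 5.2. We call $(s,\ell)$ a *resonance* if $\zeta(\cdot,\ell)$ has a pole at $s$. Resonances are repeated according to the order of the pole.

**Theorem A.** *Let $f$ be a hyperbolic rational map and let $\varepsilon>0$.*

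1. *There are only finitely many resonances $(s,\ell)\in\mathbb C\times\mathbb Z$ with $\operatorname{Re}s\ge1+\varepsilon$.*
2. *If $J$ lies in a circle and $f$ is not conjugate to $z^{\pm d}$, there are only finitely many resonances $(s,0)$ with $\operatorname{Re}s\ge\frac12+\varepsilon$.*

The theorem has content in two cases.

- *Complex case:* $\delta>1$. We put $\kappa=2$.
- *Real case:* $f$ is as in part 2 and $\delta>\frac12$. We put $\kappa=1$ and consider only $\ell=0$.

By [Z], the complex case includes every hyperbolic polynomial with connected Julia set that is not conjugate to $z^d$.

For an arc $I\subset\mathbb T=\mathbb R/2\pi\mathbb Z$ write $c_\ell(I)=\frac1{2\pi}\int_Ie^{-i\ell\alpha}d\alpha$. Write also $\operatorname{Li}(x^s)=\int_2^xv^{s-1}\,dv/\log v$.

**Theorem B.** *In either case let*
$$
\beta=\delta-\frac{2\delta-\kappa}{3\delta+2-\kappa},
$$
*and let $(s_j,\ell_j)$ be the finitely many resonances with $\operatorname{Re}s_j>\beta$. For every $\varepsilon>0$,*
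$$
\#\{O:\ |\lambda(O)|\le x,\ \arg\lambda(O)\in I\}=\sum_jc_{\ell_j}(I)\operatorname{Li}(x^{s_j})+O(x^{\beta+\varepsilon}).
$$
*In the complex case this holds uniformly over all arcs $I$. In the real case it holds for $I=\mathbb T$.*

The proofs go through the skew product
$$
F(z,p)=\Big(f(z),\ \frac{p+\theta(z)}{f'(z)}\Big).\tag{1.1}
$$
Here $f$ may be any holomorphic map with a repeller $X$, and $\theta$ any function holomorphic near $X$. For rational maps we take $\theta=f''/f'$. The Jacobian of $F$ equals $1$.

**Definition (Partial captivity).** Let $N_n(R)$ be the largest number of $F^n$-preimages $(y,q)$ with $|q|\le R$ that a point $(z,p)$ can have, for $z$ in a fixed small neighbourhood of $X$. Following [F], we call $F$ *partially captive* if $\frac1n\log N_n(R)\to0$ for every $R>0$.

**Theorem C.** *Let $f:\mathbb T\to\mathbb T$ be a real analytic, orientation preserving expanding map. Let $\tau:\mathbb T\to\mathbb R$ be real analytic and let $\theta=\tau'$. Then $F$ is partially captive if and only if $\tau$ is not of the form $u\circ f-u+c$ with $u$ continuous and $c$ constant.*

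*In that case, for every real $W\in C^1(\mathbb T)$ and every $\varepsilon>0$, there are $C,t_0$ such that the operators $\mathcal L_tu(x)=\sum_{f(y)=x}e^{W(y)+it\tau(y)}u(y)$ satisfy*
$$
\|\mathcal L_t^nu\|_{L^2}\le Ce^{n(M+\varepsilon)}\|u\|_{H^1}\qquad(n\ge0,\ |t|\ge t_0).
$$
*Here $M$ is the maximum of $\int(W+\frac12\log f')\,d\mu$ over invariant probability measures $\mu$.*

Each backward orbit of $f$ in $X$ determines an unstable leaf of $F$. We say that the leaves are *distinct* if different backward orbits of one point never give the same leaf, see Definition 2.1. Distinct leaves may cross, and may be tangent. All the results above rest on the following one.

**Theorem D.** *Suppose that the leaves of $F$ are distinct.*

1. *For every ergodic $F$-invariant probability measure with compact support in $X\times\mathbb C$, the map $F$ is injective on a set of full measure.*
2. *$F$ is partially captive.*

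**On the Möbius case.** For a convex cocompact Kleinian group, the zeros of Selberg's zeta function in $\operatorname{Re}s>1$ come from eigenvalues of the Laplacian, and there are finitely many of them [LP], [PP]. For Fuchsian groups the half-plane is $\operatorname{Re}s>\frac12$. No such self-adjoint description is known for rational maps. The problem treated here is whether these half-planes survive without it.

The closest results are by Naud [N], for real Cantor sets, and by Oh and Winter [OW], for hyperbolic rational maps. They use Dolgopyat's method [D]. It gives a strip of unspecified small width to the left of $\delta$, and an error $O(x^{\delta-\eta})$ with unspecified $\eta>0$. Theorem A reaches any width less than $\delta-\kappa/2$, at the price of finitely many exceptions. By [OW], all resonances in Theorem B other than $(\delta,0)$ have real part less than $\delta$.

At $\delta=\kappa$ our formula for $\beta$ gives $3/4$ and $5/3$. These are the classical exponents in the prime geodesic theorems of Selberg–Huber and Sarnak [S].

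**Generic case.** Tsujii [T] obtained bounds like the one in Theorem C for generic suspensions of linear expanding maps. Faure [F] derived them for circle extensions, assuming partial captivity. Nakano, Tsujii and Wittsten [NTW] proved that this assumption is generic. A stronger condition was checked in [AFW] for certain systems with Möbius branches.

As far as we know, partial captivity had not been verified for any given analytic extension of a circle map, including Faure's model $f(x)=2x$, $\tau(x)=\cos x$. Theorem C decides it in all orientation preserving analytic cases. In the model, with $W=-\log2$, it gives the rate $e^M=1/\sqrt2$.

For a linear base and the SRB measure, Ren [Re] computed the dimension of solenoids such as (1.1). Partial captivity concerns the worst point, so it requires information on all invariant measures.

**Motivation.** The set of bounded orbits of $F$ is a projection of a solenoid. Its horizontal cylinders project to thin strips, which cross each other.

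We take the following idea from Mohammadpour, Przytycki and Rams [MPR], who developed it from Hasselblatt and Schmeling [HS]. Under transversality, the crossing of two strips meets only boundedly many vertical cylinders of the same width. So the number of vertical cylinders *contaminated* by crossings along a given strip is at most a constant times the number of strips. In a thin solenoid there are exponentially fewer regular strips than regular vertical cylinders, and a typical point escapes contamination.

Our solenoid is not thin. Since $F$ preserves area, the two numbers have the same exponential order. However, if the projection is not almost everywhere injective, a typical point lies in exponentially many strips. This restores the missing exponential factor.

Nor is our solenoid transversal. We therefore lift the leaves to their $k$-jets. For large $k$ the lifted solenoid is embedded. If it is almost everywhere embedded at level $k+1$, then typical crossings at level $k$ are transversal, and the count applies. In this way we descend to $k=0$.

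**Outline.** In Section 2 we introduce the leaves and show that they are distinct in our examples. Section 3 contains the count and proves Theorem D. In Section 4 we estimate transfer operators and prove Theorem C. Theorems A and B are proved in Sections 5 and 6. Section 7 discusses the limits of the results.

The letter $C$ denotes positive constants which may change from line to line. They do not depend on the number of iterates or on the frequency, unless this is indicated.

## 2. Leaves of the solenoid

We work in $\mathbb C$ or in $\mathbb C/2\pi\mathbb Z$. A *repeller* is a compact set $X$ with a map $f$, holomorphic on a neighbourhood of $X$, such that $f(X)=X=f^{-1}(X)$ and $|(f^n)'|>1$ on $X$ for some $n$.

We use the following standard facts, see [PU]. After shrinking the domain of $f$, there is a small neighbourhood $U$ of $X$ such that $f^{-1}(\overline U)$ is a compact subset of $U$. There are $r_0>0$ and $\rho<1$ such that $f$ is injective on discs of radius $r_0$ centred in $\overline U$. For $z\in\overline U$ and $y\in f^{-n}(z)$, the branch $g_y$ of $f^{-n}$ taking $z$ to $y$ is univalent on $B(z,2r_0)$, and on this disc
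$$
|g_y'|\le C\rho^n,\qquad C^{-1}\le|g_y'|/|g_y'(z)|\le C.\tag{2.1}
$$
Different branches have disjoint images. Comparing areas, we get
$$
\sum_{y\in f^{-n}(z)}|g_y'(z)|^2\le C.\tag{2.2}
$$

For a rational map we take $X=J$. In the complex case we arrange that $\infty\notin J$. In the real case we place $J$ in the unit circle, which $f$ then maps into itself, and use the coordinate $x$ given by $z=e^{ix}$. Thus $X\subset\mathbb T$.

With $g_j=f^{n-j}\circ g_y$ put $P_y=\sum_{j=1}^n(\theta\circ g_j)\,g_j'$. These functions are uniformly bounded, and by induction
$$
F^n(y,q)=\big(z,\ P_y(z)+q\,g_y'(z)\big).\tag{2.3}
$$
If $\theta=\tau'$, then $P_y=(\sum_{j=1}^n\tau\circ g_j)'$. If $\theta=f''/f'$, then $P_y=-g_y''/g_y'$.

Let $\hat X$ be the space of orbits $\hat x=(x_n)_{n\in\mathbb Z}$ in $X$, and let $\hat f$ be the shift. Let $g_{\hat x,n}$ be the branch of $f^{-n}$ taking $x_0$ to $x_{-n}$.

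**Definition 2.1.** The *leaf* of $\hat x$ is the holomorphic function $P_{\hat x}=\lim_nP_{x_{-n}}$ on $B(x_0,2r_0)$. The leaves are *distinct* if $x_0=y_0$ and $\hat x\ne\hat y$ imply $P_{\hat x}\not\equiv P_{\hat y}$. The *$k$-jet projection* is the continuous map
$$
\pi_k(\hat x)=\big(x_0,P_{\hat x}(x_0),P'_{\hat x}(x_0),\dots,P^{(k)}_{\hat x}(x_0)\big).
$$

By (2.1),
$$
|P_{\hat x}-P_{x_{-n}}|\le C|g'_{\hat x,n}(x_0)|\quad\text{on }B(x_0,2r_0).\tag{2.4}
$$
Near $x_0$ we also have
$$
P_{\hat x}=\big((\theta+P_{\hat f^{-1}\hat x})\circ g_{\hat x,1}\big)\,g'_{\hat x,1}.\tag{2.5}
$$
In particular $\pi_0\circ\hat f=F\circ\pi_0$.

**Lemma 2.2.** *For each $k$, the point $\pi_k(\hat f^{-1}\hat x)$ and the pair $(\pi_k(\hat x),x_{-1})$ determine each other. If the leaves are distinct, then $\pi_k$ is injective for some $k$.*

*Proof.* The first assertion follows from (2.5). The second is a compactness argument, compare [RS, Lemma 5.2]. The set of pairs $(\hat x,\hat y)$ with $x_0=y_0$ and $x_{-1}\neq y_{-1}$ is compact. Its closed subsets $\{\pi_k(\hat x)=\pi_k(\hat y)\}$ decrease with $k$, and by analyticity their intersection is empty. So one of them is empty. For this $k$, the point $\pi_k(\hat x)$ determines $x_{-1}$, hence $\pi_k(\hat f^{-1}\hat x)$, hence the whole orbit. ∎

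The next lemma is due to Gao and Shen [GS]. We include a proof which, like theirs, uses the group structure of the solenoid.

**Lemma 2.3.** *In the setting of Theorem C, if the leaves are not distinct, then $\tau=u\circ f-u+c$ with $u$ analytic.*

*Proof.* Conjugate $f$ to $x\mapsto dx$ by a Hölder homeomorphism, and let $\tilde\tau$ be $\tau$ in the new coordinate. Then $\hat X$ is a compact abelian group with dual group $\mathbb Z[1/d]$. It carries the minimal flow $(\hat x+v)_n=x_n+d^nv$, $v\in\mathbb R$. Consider the continuous cocycle over this flow
$$
A(\hat x,v)=\sum_{n\ge1}\big(\tilde\tau(x_{-n}+d^{-n}v)-\tilde\tau(x_{-n})\big).
$$

Suppose that $\hat x$ and $\hat x+\hat e$ have the same leaf, where $\hat e\ne0$ and $e_0=0$. By analyticity in the original coordinate, $A(\hat x+\hat e,v)=A(\hat x,v)$ for all $v\in\mathbb R$. The set of $\hat x$ with this last property is closed and invariant under the flow, so it is all of $\hat X$.

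Let $a_j$ be the Fourier coefficients of $\tilde\tau$, with $a_j=0$ for $j\notin\mathbb Z$. For $k\ne0$ in $\mathbb Z[1/d]$ put $b(k)=\sum_{n\in\mathbb Z}a_{kd^n}$. The Fourier coefficient of $A(\cdot,v)$ at a non-integer $k$ is $(e^{ikv}-1)b(k)$. It vanishes if the character $k$ is non-trivial at $\hat e$.

The subgroup $\{e_0=0\}$ is the group of $d$-adic integers, which is torsion-free. So for each $k\neq0$ some character $kd^{-N}$ is non-trivial at $\hat e$, and such a character is not an integer. Since $b(k)=b(kd^{-N})$, we get $b\equiv0$. Hence $A(\hat x,v)$ depends only on $x_0$ and $v$.

Thus all the leaves are restrictions of one analytic function $P$ on $\mathbb T$. By (2.5), $(P\circ f)f'=\tau'+P$. Integration gives $\int P=0$, so $P=u'$ for a function $u$ as required. ∎

For rational maps we use Levin's theorem on symmetries of Julia sets. Let $\mu_f$ be the measure of maximal entropy. It has support $J$, has no atoms, and satisfies $f^*\mu_f=d\,\mu_f$.

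**Theorem** (Levin [L], see also [LePr]). *Suppose that $f$ is not a Lattès map and is not conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial. Let $B$ be a disc centred in $J$. Consider a family of univalent maps $S$ on $B$ with $S^{-1}(J)=J\cap B$ and $S^*\mu_f=\mu_f|_B$. If the family is normal and has no constant limit function, then it is finite.*

Among the excluded maps only $z^{\pm d}$ are hyperbolic.

**Lemma 2.4.** *If $f$ is a hyperbolic rational map not conjugate to $z^{\pm d}$, and $\theta=f''/f'$, then the leaves are distinct.*

*Proof.* We use the linearizing charts of [LM],
$$
Y_{\hat x}=\lim_{n\to\infty}\frac{g_{\hat x,n}-x_{-n}}{g'_{\hat x,n}(x_0)}.
$$
They are univalent on $B(x_0,2r_0)$, with $Y_{\hat x}(x_0)=0$, $Y'_{\hat x}(x_0)=1$ and $Y''_{\hat x}/Y'_{\hat x}=-P_{\hat x}$. Near $x_0$ they satisfy
$$
Y_{\hat f^{-n}\hat x}\circ g_{\hat x,n}=g'_{\hat x,n}(x_0)\,Y_{\hat x}.
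$$

Suppose that $x_0=y_0$, $\hat x\ne\hat y$ and $P_{\hat x}\equiv P_{\hat y}$. By (2.5) we may shift both orbits so that $x_{-1}\ne y_{-1}$. We have $Y_{\hat x}=Y_{\hat y}$. Put
$$
c_n=\frac{g'_{\hat y,n}(x_0)}{g'_{\hat x,n}(x_0)},\qquad S_n=Y_{\hat f^{-n}\hat y}^{-1}\circ\big(c_nY_{\hat f^{-n}\hat x}\big).
$$
Exchanging the orbits if necessary, we have $|c_n|\le1$ for infinitely many $n$. We consider only these $n$. By Koebe's theorems, $S_n$ is univalent on $B(x_{-n},r)$ for a fixed $r>0$, and its image has diameter at most $C|c_n|$.

Near $x_0$ we have $S_n\circ g_{\hat x,n}=g_{\hat y,n}$. By the identity theorem,
$$
f^n\circ S_n=f^n\quad\text{on }B(x_{-n},r).\tag{2.6}
$$
Therefore $S_n$ preserves $J$ and $\mu_f$ in the sense of Levin's theorem. The numbers $\mu_f(B(x_{-n},r))$ are bounded away from $0$, and $\mu_f$ has no atoms. Hence $|S_n'(x_{-n})|=|c_n|$ is bounded away from $0$.

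Pass to a subsequence with $x_{-n}\to a$ and $x_{-n}\in B(a,r/2)$. On this disc the maps $S_n$ form a normal family without constant limits. So $S_n=S_m$ for some $n<m$. Since $S_m(x_{-m})=y_{-m}$, equation (2.6) gives $y_{n-m}=x_{n-m}$. Hence $y_{-1}=x_{-1}$, a contradiction. ∎

## 3. Crossings vs entropy

**Proposition 3.1.** *Let $\mu$ be an ergodic $\hat f$-invariant probability measure and let $k\ge0$. If $\pi_{k+1}$ is injective on a set of full measure, then so is $\pi_k$.*

*Proof.*

Step 1. *Entropy of the fibres.* Let $\mu_{\hat x}$ be the conditional measures of $\mu$ on the fibres of $\pi_k$, chosen to depend only on $\pi_k(\hat x)$. Given $\pi_k(\hat x)$, the point $x_{-1}$ ranges over the finite set $f^{-1}(x_0)$. Let
$$
h^{\rm fib}=H_\mu(x_{-1}\mid\pi_k).
$$
This is a folding entropy in the sense of [R2]. If $h^{\rm fib}=0$, then $x_{-1}$ is almost everywhere a function of $\pi_k(\hat x)$. By Lemma 2.2 and invariance, so is the whole orbit, and we are done. Suppose therefore that $h^{\rm fib}>0$.

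Step 2. *Transversal pairs.* Put $\mu^{(2)}=\int\mu_{\hat x}\times\mu_{\hat x}\,d\mu$. Both its marginals equal $\mu$. It is carried by pairs with equal $k$-jets, and it gives positive mass to pairs with $\hat x\ne\hat y$. By hypothesis, almost every such pair has different $(k+1)$-jets. So for some $\alpha>0$ the set
$$
G=\big\{(\hat x,\hat y):\ \pi_k(\hat x)=\pi_k(\hat y),\ \ |(P_{\hat x}-P_{\hat y})^{(k+1)}(x_0)|\ge\alpha\big\}
$$
has $\mu^{(2)}(G)>0$. By Cauchy's estimates and Taylor's formula there is $r_1>0$ such that, for all pairs in $G$,
$$
|(P_{\hat x}-P_{\hat y})^{(k)}(z)|\ge\tfrac\alpha2|z-x_0|\qquad\text{if }|z-x_0|\le r_1.\tag{3.1}
$$

Step 3. *Regular cylinders.* Cover $X$ by finitely many discs whose diameters are less than $r_1$ and small compared with $r_0$. Let $\xi$ be the partition of $X$ they generate, and let $\partial$ be the union of their boundary circles. Monotone functions are differentiable almost everywhere, so we can choose the radii so that
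$$
\mu\{\operatorname{dist}(x_0,\partial)\le r\}\le Cr\quad\text{for all }r>0.\tag{3.2}
$$
The *horizontal cylinder* $H_n(\hat x)$ consists of the orbits visiting the same atoms of $\xi$ as $\hat x$ at the times $-n,\dots,0$. The *vertical cylinder* $V_m(\hat x)$ is defined likewise with the times $1,\dots,m$.

Let $h$ be the entropy of $\mu$ with respect to $\xi$, and let $\chi=\int\log|f'(x_0)|\,d\mu>0$. Fix a small $\varepsilon>0$ and put $m=\lfloor(1-3\varepsilon/\chi)n\rfloor$. Call $\hat x$ *$n$-regular* if the following hold:

- (a) $\mu(H_n(\hat x))\ge e^{-n(h+\varepsilon)}$;
- (b) $\mu(H_n(\hat x)\cap V_m(\hat x))\le e^{-(n+m)h+\varepsilon n}$;
- (c) $\mu_{\hat x}(H_n(\hat x))\le e^{-n(h^{\rm fib}-\varepsilon)}$;
- (d) $|g'_{\hat x,n}(x_0)|\le e^{-n(\chi-\varepsilon)}$, and $|(f^j)'(x_0)|\le e^{j\chi+\varepsilon n}$ for $0\le j\le n$;
- (e) $\operatorname{dist}(x_j,\partial)>n^{-2}$ for $0\le j\le n$.

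Each condition holds with probability tending to $1$. For (a) and (b) this follows from the Shannon–McMillan–Breiman theorem and invariance. For (d) it follows from Birkhoff's theorem, and for (e) from (3.2).

For (c), note that $f$ is injective on the atoms of $\xi$. By Lemma 2.2, knowing $\pi_k(\hat x)$ and $H_j(\hat x)$ is therefore the same as knowing $\pi_k(\hat f^{-j}\hat x)$. With $\mathcal I(\hat x)=-\log\mu_{\hat x}(H_1(\hat x))$, the chain rule gives
$$
-\log\mu_{\hat x}(H_n(\hat x))=\sum_{j=0}^{n-1}\mathcal I(\hat f^{-j}\hat x).
$$
Since $\int\mathcal I\,d\mu=h^{\rm fib}$, Birkhoff's theorem applies again.

Let $G_n$ be the set of pairs in $G$ whose two members are $n$-regular. We have shown that $\mu^{(2)}(G_n)\to\mu^{(2)}(G)>0$.

Step 4. *One crossing contaminates one vertical cylinder.* Let $(\hat x,\hat y)$ and $(\hat x^*,\hat y^*)$ belong to $G_n$, with $H_n(\hat x)=H_n(\hat x^*)$ and $H_n(\hat y)=H_n(\hat y^*)$. We claim that $V_m(\hat x)=V_m(\hat x^*)$ if $n$ is large.

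First, $g_{\hat x,j}=g_{\hat x^*,j}$ on $B(x_0,r_0)$ for $j\le n$. Indeed, if this holds for $j-1$, then $g_{\hat x,j}(x_0^*)$ and $x^*_{-j}$ have the same image under $f$. Both lie within $C\operatorname{diam}\xi<r_0$ of $x_{-j}$, so they coincide. The same holds for $\hat y$ and $\hat y^*$.

By (2.4) and (d), the differences $P_{\hat x}-P_{\hat x^*}$ and $P_{\hat y}-P_{\hat y^*}$ are at most $Ce^{-n(\chi-\varepsilon)}$ in modulus on $B(x_0,r_0)$. The function $(P_{\hat x^*}-P_{\hat y^*})^{(k)}$ vanishes at $x_0^*$. So Cauchy's estimates and (3.1) give
$$
\tfrac\alpha2|x_0^*-x_0|\le|(P_{\hat x}-P_{\hat y})^{(k)}(x_0^*)|\le Ce^{-n(\chi-\varepsilon)}.\tag{3.3}
$$

Let $1\le j\le m$. By Koebe's one-quarter theorem and (d), the branch of $f^{-j}$ taking $x_j$ to $x_0$ maps $B(x_j,n^{-2})$ onto a set containing the disc around $x_0$ of radius
$$
\tfrac14n^{-2}e^{-j\chi-\varepsilon n}\ge\tfrac14n^{-2}e^{-n(\chi-2\varepsilon)}.
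$$
By (3.3) this disc contains $x_0^*$ when $n$ is large. Hence $|x_j^*-x_j|<n^{-2}$, and by (e) these two points lie in the same atom. This proves the claim.

Step 5. *The count.* Consider the triples
$$
(H,H',V)=\big(H_n(\hat x),H_n(\hat y),V_m(\hat x)\big),\qquad(\hat x,\hat y)\in G_n.
$$
By (a) and Step 4 there are at most $e^{2n(h+\varepsilon)}$ of them.

Fix one triple. If a fibre of $\pi_k$ contains an $n$-regular point of $H'$, then by (c) its conditional measure gives $H'$ mass at most $e^{-n(h^{\rm fib}-\varepsilon)}$. So the pairs in $G_n$ with this triple have total mass at most $\mu(H\cap V)\,e^{-n(h^{\rm fib}-\varepsilon)}$. Using (b) we obtain
$$
\mu^{(2)}(G_n)\le e^{2n(h+\varepsilon)}\,e^{-(n+m)h+\varepsilon n}\,e^{-n(h^{\rm fib}-\varepsilon)}\le C\exp n\big((4+3h/\chi)\varepsilon-h^{\rm fib}\big).
$$
For small $\varepsilon$ this tends to $0$, which contradicts Step 3. ∎

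**Remark 3.2.** In [MPR] the regular strips are exponentially fewer than the vertical cylinders, and this alone gives decay. In Step 5 the corresponding factors cancel, and all the decay comes from (c). Counting pairs in this way is also close to Kaufman's proof of the projection theorem [K].

*Proof of Theorem D.* Let $\nu$ be a measure as in part 1. Its natural extension is carried by bounded orbits $(x_n,p_n)_{n\in\mathbb Z}$. By (2.3), each of them satisfies $p_0=P_{\hat x}(x_0)$. So $\nu=(\pi_0)_*\mu$ for an ergodic measure $\mu$ on $\hat X$. By Lemma 2.2 and descending induction with Proposition 3.1, $\pi_0$ is injective almost everywhere. It therefore conjugates $F$ to the invertible map $\hat f$, modulo null sets. This proves part 1.

For part 2 we argue as in Misiurewicz's proof of the variational principle. Suppose that $N_n(R)\ge e^{cn}$ along a subsequence, with $c>0$. Choose a set $E_n$ of at least $e^{cn}$ points $(y,q)$ with $|q|\le R$ and with a common $F^n$-image over $\overline U$. Let $\upsilon_n$ be the uniform measure on $E_n$, and put
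$$
\nu_n=\frac1n\sum_{j=0}^{n-1}F^j_*\upsilon_n.
$$
By (2.3) these measures are supported in one compact set. Let $\nu$ be a weak limit along a further subsequence. It is $F$-invariant and carried by $X\times\mathbb C$.

Let $\xi,\eta$ be finite partitions with $\nu$-null boundaries, with $F$ injective on the atoms of $\xi$. Write $H(\cdot)$ for the entropy of a finitely supported measure. Then
$$
H_{F^j_*\upsilon_n}(\xi\mid F^{-1}\eta)\ge H(F^j_*\upsilon_n)-H(F^{j+1}_*\upsilon_n).
$$
The right-hand sides add up to $\log\#E_n$. Conditional entropy is concave in the measure, so $H_{\nu_n}(\xi\mid F^{-1}\eta)\ge c$. Letting $n\to\infty$ and then refining $\eta$, we get
$$
H_\nu(\xi\mid F^{-1}\mathcal B)\ge c,
$$
where $\mathcal B$ is the Borel $\sigma$-algebra.

Invariant sets belong to $F^{-1}\mathcal B$. So the left-hand side is the average of the same quantity over the ergodic components of $\nu$. By part 1 it vanishes for each component. This is a contradiction. ∎

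## 4. Transfer operators

For $z\in\overline U$, $p\in\mathbb C$ and $y\in f^{-n}(z)$ put $q_y=(p-P_y(z))/g_y'(z)$, so that $F^n(y,q_y)=(z,p)$. Define
$$
K_n=\sup_{z,p}\ (1+|p|^2)\sum_{y\in f^{-n}(z)}\frac1{1+|q_y|^2}.
$$

**Lemma 4.1.** *If $F$ is partially captive, then $K_n\le e^{o(n)}$.*

*Proof.* Take $R\ge1$ larger than twice the common bound of the functions $|P_y|$. If $|p|\ge R$, then $|q_y|\ge|p|/(2|g_y'(z)|)$. By (2.2), for every $n\geq0$,
$$
\sum_y(1+|q_y|^2)^{-1}\le C|p|^{-2}.\tag{4.1}
$$
If $|p|<R$, sort the backward $F$-orbits of $(z,p)$ of length $n$ by the first time $j$ at which the second coordinate has modulus at least $R$. At most $N_n(R)$ orbits have no such time. For a given $j$ there are at most $CN_{j-1}(R)$ initial segments of length $j$. By (4.1), all the continuations of one segment contribute at most $C$ together. Hence $K_n\le C\sum_{j=0}^nN_j(R)$. ∎

From now on we treat two settings together. If $\kappa=2$, functions are defined on $U\subset\mathbb C$. If $\kappa=1$, we assume that $X\subset\mathbb T$ and that $f$ and $\theta$ are real on the real axis. Then $U$ and all discs are replaced by their real parts.

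Consider weights $w=Ae^{i\Phi}$. The amplitude $A$ ranges over a $C^1$-compact family of positive functions. The function $e^{i\Phi}$ is single-valued, and locally
$$
d\Phi=\operatorname{Re}(\omega\,\theta\,dz)
$$
for a *frequency* $\omega\in\mathbb C$, real if $\kappa=1$. Put $T=\max(1,|\omega|)$ and
$$
\mathcal Lu(z)=\sum_{f(y)=z}w(y)u(y),\qquad\|u\|_T^2=\int_U\big(|u|^2+T^{-2}|\nabla u|^2\big).
$$
Write $w_n=\prod_{j<n}w\circ f^j$, and define $A_n$ in the same way.

The next estimate is a form of the almost orthogonality argument of [T] and [F].

**Proposition 4.2.** *Let $\Lambda_n=\sup_XA_n|(f^n)'|^{\kappa/2}$. For every $n\ge1$ there is $T_0(n)$ such that*
$$
\|\mathcal L^nu\|_T^2\le CK_n\Lambda_n^2\,\|u\|_T^2\qquad\text{for }T\ge T_0(n).
$$
*The constant $C$ does not depend on $n$.*

*Proof.* For $z_0\in\overline U$ and $y\in f^{-n}(z_0)$ put $p_y=P_y(z_0)$ and $r_y=|g_y'(z_0)|$. Choose $r=r(n)$, independent of $z_0$, so small that on $B=B(z_0,2r)$ we have $|P_y-p_y|\le r_y$ and $g_y(B)\subset U$ for all $y$. Let $0\le\psi\le1$ be a smooth cutoff supported in $B$ and equal to $1$ on $B(z_0,r)$. Then
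$$
\psi\,\mathcal L^nu=\sum_yv_y,\qquad v_y=\psi\cdot(w_nu)\circ g_y.
$$

The phase of $w_n\circ g_y$ has differential $\operatorname{Re}(\omega P_y\,dz)$. Hence
$$
\big|\nabla\big(e^{-i\operatorname{Re}(\omega p_yz)}v_y\big)\big|\le\Big(A_n\cdot\big((Tr_y+C_n)|u|+Cr_y|\nabla u|\big)\Big)\circ g_y,
$$
where $C_n$ accounts for the derivatives of $\psi$ and of $\log A_n\circ g_y$. Take $T>1$ so large that $Tr_y\ge C_n$ for all $z_0$ and $y$.

Let $\tilde v(p)$ be the Fourier transform of $v$ with kernel $e^{-i\operatorname{Re}(\omega pz)}$, normalized to be unitary. By Plancherel's theorem, a change of variables and bounded distortion,
$$
\begin{aligned}
\int\Big(1+\frac{|p-p_y|^2}{r_y^2}\Big)|\tilde v_y(p)|^2dp
&=\|v_y\|_{L^2}^2+\frac{\big\|\nabla\big(e^{-i\operatorname{Re}(\omega p_yz)}v_y\big)\big\|_{L^2}^2}{T^2r_y^2}\\
&\le C\Lambda_n^2\int_{g_y(B)}\big(|u|^2+T^{-2}|\nabla u|^2\big).
\end{aligned}
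$$
By the Cauchy–Schwarz inequality and the definition of $K_n$,
$$
(1+|p|^2)\Big|\sum_y\tilde v_y(p)\Big|^2\le K_n\sum_y\Big(1+\frac{|p-p_y|^2}{r_y^2}\Big)|\tilde v_y(p)|^2.
$$
Integrating in $p$, we get
$$
\int_{B(z_0,r)}\big(|\mathcal L^nu|^2+T^{-2}|\nabla\mathcal L^nu|^2\big)\le CK_n\Lambda_n^2\int_{f^{-n}(B)}\big(|u|^2+T^{-2}|\nabla u|^2\big).
$$
Finally, cover $\overline U$ by discs $B(z_0,r)$ whose doubles overlap at most an absolute number of times, and sum. ∎

*Proof of Theorem C.* If $\tau$ is not of the stated form, then $F$ is partially captive by Lemma 2.3 and Theorem D.

Conversely, let $\tau=u\circ f-u+c$. Telescoping gives $\int_{x_0}^zP_{\hat x}=u(z)-u(x_0)$, so $u$ is analytic. Then $F(y,u'(y))=(f(y),u'(f(y)))$. Hence $N_n(R)\ge(\deg f)^n$ for $R\ge\sup|u'|$.

For the estimate take $A=e^W$ and $\omega=t$. We have $\frac1n\log\Lambda_n\to M$. By Lemma 4.1 and Proposition 4.2 there is $n_0$ such that $\|\mathcal L^{n_0}\|_T\le e^{n_0(M+\varepsilon)}$ for all large $T$. The norms $\|\mathcal L^j\|_T$ with $j<n_0$ are bounded for large $T$. It remains to iterate, and to note that $\|u\|_{L^2}\le\|u\|_T\le\|u\|_{H^1}$. ∎

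From here to the end of Section 6, $f$ is a rational map in the complex or the real case. We put
$$
s=\sigma+it,\qquad w=|f'|^{-s}(f'/|f'|)^\ell.
$$
Thus $\theta=f''/f'$, $A=|f'|^{-\sigma}$ and $\omega=-t-i\ell$. Constants are uniform for $\sigma$ in compact sets.

We use two standard consequences of the existence of a $\delta$-conformal measure [PU]. For $z\in\overline U$ and $r\le1$,
$$
\sum_{y\in f^{-n}(z)}|g_y'(z)|^\delta\le C,\qquad\operatorname{Leb}_\kappa\{\operatorname{dist}(\cdot,J)\le r\}\le Cr^{\kappa-\delta}.\tag{4.2}
$$
On Lipschitz functions on $J$ we use the norm $|u|_T=\sup|u|+T^{-1}\operatorname{Lip}u$, and the same symbol for the operator norm.

**Proposition 4.3.** *For every $\varepsilon>0$ there are $C$, $T_0$ and $\gamma<1$ such that*
$$
|\mathcal L^n|_T\le CT^{\delta/2}\gamma^n\qquad\text{for }n\ge0,\quad\kappa/2+\varepsilon\le\sigma\le3,\quad T\ge T_0.
$$

*Proof.* By Lemma 2.4 and Theorem D, $F$ is partially captive. Also $\Lambda_n\le C\rho^{\varepsilon n}$. As in the preceding proof, there is $\gamma_0<1$ such that for large $T$
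$$
\|\mathcal L^nu\|_T\le C\gamma_0^n\|u\|_T.\tag{4.3}
$$

For $u$ locally Lipschitz on $U$ put $\|u\|_*=\|u\|_\infty+T^{-1}\|\nabla u\|_\infty$. Differentiating $\mathcal L^nu$ and using (4.2), we get for $n\ge1$
$$
\|\mathcal L^nu\|_*\le C\rho^{n(\sigma+1-\delta)}\|u\|_*+C_n\sup_{f^{-1}(U)}|u|.
$$
Here $\sigma+1-\delta\ge\varepsilon$, because $\delta\le\kappa\le2$. Fix $n_1$ for which the first coefficient is at most $\frac14$. For small $a>0$, averaging over discs of radius $a/T$ gives
$$
\sup_{f^{-1}(U)}|u|\le a\|u\|_*+C(T/a)^{\kappa/2}\|u\|_{L^2(U)}.
$$
Choose $a$ with $aC_{n_1}\le\frac14$. Then
$$
\|\mathcal L^{n_1}u\|_*\le\tfrac12\|u\|_*+CT^{\kappa/2}\|u\|_{L^2(U)}.
$$
Iterating this and using (4.3), we find $\gamma<1$ such that
$$
\|\mathcal L^nu\|_*\le C\gamma^n\big(\|u\|_*+T^{\kappa/2}\|u\|_T\big).\tag{4.4}
$$

A Lipschitz function $u$ on $J$ has an extension supported in the $1/T$-neighbourhood of $J$, with $\|u\|_*\le C|u|_T$. By (4.2) it satisfies $\|u\|_T\le CT^{(\delta-\kappa)/2}|u|_T$. The values of $\mathcal L^nu$ on $J$ do not depend on the extension, so (4.4) completes the proof. ∎

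## 5. Zeta functions

We have $\zeta=\exp\sum_{n\ge1}Z_n/n$, where
$$
Z_n=\sum_{x\in J,\ f^n(x)=x}w_n(x).
$$
We compare $Z_n$ with $\mathcal L^n$ by the telescoping argument of Ruelle [R1] and Haydn [H]. We use partitions of unity in place of Markov partitions, so that each periodic point is counted exactly once.

Choose finitely many points $z_a\in J$ and smooth functions $\psi_a\ge0$, supported in $B(z_a,r_0/2)$, with $\sum_a\psi_a=1$ on $J$. For $m\ge0$ and $y\in f^{-m}(z_a)$, let $\varphi$ be the function on $J$ which equals $\psi_a\circ f^m$ on
$$
D_\varphi=J\cap g_y(B(z_a,r_0))
$$
and vanishes elsewhere. Put $y_\varphi=y$ and $r_\varphi=|g_y'(z_a)|$.

For each $m$ these functions form a partition of unity $\mathcal F_m$ on $J$. They satisfy $\operatorname{diam}D_\varphi\le Cr_\varphi$ and $\operatorname{Lip}\varphi\le C/r_\varphi$. By (4.2),
$$
\sum_{\varphi\in\mathcal F_m}r_\varphi^{\delta+\eta}\le C\rho^{\eta m}\qquad\text{for bounded }\eta\ge0.\tag{5.1}
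$$

We have $\mathcal L^m(\varphi v)=\psi_a\cdot(w_mv)\circ g_y$. Moreover $|w_m\circ g_y|\le Cr_\varphi^\sigma$, and $|\nabla(w_m\circ g_y)|\le CTr_\varphi^\sigma$ because $P_y$ is bounded. Therefore
$$
|\mathcal L^m(\varphi v)|_T\le Cr_\varphi^\sigma\Big(\sup_{D_\varphi}|v|+r_\varphi\operatorname{Lip}v\Big).\tag{5.2}
$$
Define finite rank operators $\mathcal E_m$ and numbers $B_m$ by
$$
\mathcal E_mu=\sum_{\varphi\in\mathcal F_m}u(y_\varphi)\varphi,\qquad B_m=\sum_{\varphi\in\mathcal F_m}r_\varphi^\sigma\min(1,Tr_\varphi).
$$

**Lemma 5.1.** *Let $Q$ be a bounded operator on Lipschitz functions on $J$. For $n\ge1$,*
$$
|Z_n-\operatorname{Tr}(\mathcal L^n\mathcal E_n)|\le CB_n,\qquad|\operatorname{Tr}(Q\mathcal L^n\mathcal E_n)|\le C\sum_{m=0}^nB_m\,|Q\mathcal L^{n-m}|_T.
$$

*Proof.* The first inequality is clear for bounded $n$, since $B_n$ is then bounded below. Let $n$ be large.

Consider the functions $\varphi\in\mathcal F_n$ given by pairs $(a,y)$ with $y\in B(z_a,3r_0/4)$. For each of them $g_y$ is a contraction of $\overline B(z_a,r_0)$ into itself. Its fixed point $x_\varphi$ lies in $J$, and $|x_\varphi-y_\varphi|\le Cr_\varphi$. Each fixed point of $f^n$ in $J\cap\operatorname{supp}\psi_a$ arises from exactly one such $y$. Summing over these $\varphi$ only, we get
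$$
Z_n=\sum_\varphi(\mathcal L^n\varphi)(x_\varphi),\qquad\operatorname{Tr}(\mathcal L^n\mathcal E_n)=\sum_\varphi(\mathcal L^n\varphi)(y_\varphi).
$$
The other $\varphi$ contribute nothing to the trace, because for them $\psi_a(y)=0$. Now apply (5.2) with $v=1$, together with
$$
|u(x)-u(y)|\le2\min(1,T|x-y|)\,|u|_T.\tag{5.3}
$$

For the second inequality put
$$
\Theta_m=\operatorname{Tr}(Q\mathcal L^n\mathcal E_m)=\sum_{\varphi\in\mathcal F_m}(Q\mathcal L^n\varphi)(y_\varphi).
$$
Then $|\Theta_0|\le CB_0|Q\mathcal L^n|_T$. For $1\le m\le n$,
$$
\Theta_m-\Theta_{m-1}=\sum_{\varphi\in\mathcal F_m,\ \varphi^*\in\mathcal F_{m-1}}\Big(Q\mathcal L^n(\varphi\varphi^*)(y_\varphi)-Q\mathcal L^n(\varphi\varphi^*)(y_{\varphi^*})\Big).
$$
If $\varphi\varphi^*\not\equiv0$, then $r_{\varphi^*}$ is comparable to $r_\varphi$, and $|y_\varphi-y_{\varphi^*}|\le Cr_\varphi$. For a given $\varphi$ there are boundedly many such $\varphi^*$. Indeed, for each index $a$ the corresponding images of $B(z_a,r_0)$ are disjoint, lie within $Cr_\varphi$ of $y_\varphi$, and contain discs of radius comparable to $r_\varphi$.

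By (5.2), $|\mathcal L^m(\varphi\varphi^*)|_T\le Cr_\varphi^\sigma$. So (5.3) gives $|\Theta_m-\Theta_{m-1}|\le CB_m|Q\mathcal L^{n-m}|_T$. Sum over $m$. ∎

The following lemma is classical. We include its proof, which is now short.

**Lemma 5.2.** *For every $\ell$, the function $1/\zeta(\cdot,\ell)$ extends holomorphically to $\sigma>\delta-1$.*

*Proof.* Fix $s_0$ in this half-plane. By (5.1) and (5.2), applied to $v=u-u(y_\varphi)$, we have for $s$ near $s_0$
$$
|\mathcal L^n-\mathcal L^n\mathcal E_n|_T\le C\rho^{n(\sigma+1-\delta)},\qquad B_n\le C\rho^{n(\sigma+1-\delta)}.
$$
Here $C$ depends on $s_0$ and $\ell$. So the essential spectral radius of $\mathcal L$ is at most $\rho^{\sigma+1-\delta}$.

Choose $\gamma\in(\rho^{\operatorname{Re}s_0+1-\delta},1)$ so that the circle of radius $\gamma$ misses the spectrum at $s_0$. Let $\Pi$ be the spectral projection associated with the exterior of this circle. It has finite rank and is holomorphic in $s$ near $s_0$. Lemma 5.1 with $Q=1-\Pi$ gives, uniformly near $s_0$,
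$$
Z_n=\operatorname{Tr}(\Pi\mathcal L^n\mathcal E_n)+O(n\gamma^n)=\operatorname{Tr}(\Pi\mathcal L^n)+O(n\gamma^n).
$$
Consequently
$$
\exp\Big(-\sum_n\frac{v^n}nZ_n\Big)=\det(1-v\,\Pi\mathcal L)\,\exp\Big(-\sum_n\frac{v^n}n\big(Z_n-\operatorname{Tr}\Pi\mathcal L^n\big)\Big)
$$
extends holomorphically to $|v|<1/\gamma$ and $s$ near $s_0$. These extensions are determined by their germs at $v=0$, so they agree for different $s_0$. Put $v=1$. ∎

Lemmas 5.1 and 5.2 use only expansion and (4.2), so they hold for every hyperbolic rational map.

*Proof of Theorem A.* There are no resonances with $\sigma>\delta$. So it suffices to treat the complex and the real case. Then $0<\delta-\kappa/2\le1$, and hence $\min(1,Tr)\le(Tr)^{\delta-\kappa/2}$. For $\kappa/2+\varepsilon\le\sigma\le3$, inequality (5.1) yields
$$
B_m\le CT^{\delta-\kappa/2}\rho^{\varepsilon m}.
$$
Apply Lemma 5.1 with $Q=1$, and then Proposition 4.3. For $T\ge T_0$ and some $\gamma<1$ we get
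$$
|Z_n|\le CT^{b}\gamma^n,\qquad b=\tfrac12(3\delta-\kappa).\tag{5.4}
$$
So $\sum Z_n/n$ converges, and there are no resonances in this range.

The remaining range $T\le T_0$ involves finitely many $\ell$ and a compact set of $s$ inside $\sigma>\delta-1$. By Lemma 5.2 it contains finitely many resonances. ∎

## 6. Counting cycles

*Proof of Theorem B.* With $b$ as in (5.4) we have
$$
\beta=\delta-\frac{\delta-\kappa/2}{1+b}>\frac\kappa2\ge\frac\delta2.
$$
By Theorem A we can choose $\sigma_1$ with $\kappa/2<\sigma_1<\min(\beta,\kappa/2+\varepsilon/2)$ so that no resonance has real part $\sigma_1$. By (5.4) and Cauchy's estimates,
$$
|\zeta'/\zeta(s,\ell)|\le CT^b.\tag{6.1}
$$
This holds on the whole line $\sigma=\sigma_1$, and for large $T$ in the strip $\sigma_1\le\sigma\le\frac52$.

Step 1. *Smoothing.* For a function $G$ on $\mathbb R\times\mathbb T$ put
$$
\Psi(G)=\sum_O\sum_{k\ge1}\log|\lambda(O)|\;G\big(k\log|\lambda(O)|,\ k\arg\lambda(O)\big),
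$$
$$
\tilde G(s,\ell)=\frac1{2\pi}\iint G(v,\alpha)\,e^{sv-i\ell\alpha}\,dv\,d\alpha.
$$
Let $G_0$ be the indicator function of $(-\infty,\log x]\times I$, and let $0<\Delta<\frac12$. Enlarge, respectively shrink, both factors by $\Delta$, and convolve with a smooth product bump of integral $1$ supported in $(-\Delta,\Delta)^2$. If $I=\mathbb T$, leave the second factor unchanged, so that only $\ell=0$ occurs. We obtain $G_-\le G_0\le G_+$ such that, for every $N$,
$$
|\tilde G_\pm(s,\ell)|\le\frac{C_N\,x^\sigma}{(1+|t|)(1+|\ell|)(1+\Delta T)^N}\qquad(\sigma_1\le\sigma\le\tfrac52).\tag{6.2}
$$

Step 2. *Moving the contour.* Fourier inversion gives
$$
\Psi(G_\pm)=\sum_\ell\frac1{2\pi i}\int_{\sigma=5/2}-\frac{\zeta'}{\zeta}(s,\ell)\,\tilde G_\pm(s,\ell)\,ds.
$$
By (6.1) and (6.2) we may move each line to $\sigma=\sigma_1$. The new integrals add up to $O(x^{\sigma_1}\Delta^{-b}\log^2(1/\Delta))$. We cross finitely many resonances, and each of them contributes
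$$
\tilde G_\pm(s,\ell)=c_\ell(I)\frac{x^s}s+O(\Delta x^\delta).
$$
For large $x$ take $\Delta=x^{\beta-\delta}$. Then $\Delta x^\delta=x^{\kappa/2}\Delta^{-b}=x^\beta$. Resonances with real part at most $\beta$ are absorbed in the error. Since $\Psi(G_-)\le\Psi(G_0)\le\Psi(G_+)$, we get
$$
\Psi(G_0)=\sum_jc_{\ell_j}(I)\frac{x^{s_j}}{s_j}+O(x^{\beta+\varepsilon}).
$$

Step 3. *Removing the weights.* The product defining $\zeta$ converges for $\sigma>\delta$, so there are $O(x^{\delta+\varepsilon})$ cycles with $|\lambda(O)|\le x$. Hence the terms of $\Psi(G_0)$ with $k\ge2$ contribute $O(x^{\delta/2+\varepsilon})$. Partial summation removes the factor $\log|\lambda(O)|$ and turns $x^{s_j}/s_j$ into $\operatorname{Li}(x^{s_j})$. No constant depends on $I$. ∎

## 7. Final remarks

### 7.1. On the hypotheses

For $f(z)=z^d$ we have
$$
\zeta(s,0)=\frac{1-d^{-s}}{1-d^{1-s}},
$$
which has infinitely many poles on $\operatorname{Re}s=1$. So the number $1$ in part 1 of Theorem A cannot be lowered for all hyperbolic maps at once, and the exception in part 2 is needed.

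Theorem C is false for $C^\infty$ functions. Take $f(x)=3x$, and let $\tau\ge0$ be smooth, not identically zero, and zero near the middle-thirds Cantor set. It vanishes at the fixed point $0$ and has positive mean, so it is not cohomologous to a constant. Yet $F(y,0)=(3y,0)$ on the Cantor set, so $N_n(R)\ge2^n$.

### 7.2. Generalization to analytic circle maps

Rationality of $f$ entered the proofs of Theorems A and B only through Lemma 2.4. Let $f$ be a circle map as in Theorem C, with $\log f'$ not cohomologous to a constant. Then Lemma 2.3, applied to $\tau=\log f'$, replaces Lemma 2.4, and (4.2) holds with $\delta=\kappa=1$. So part 2 of Theorem A holds for $f$, and so does Theorem B with $\beta=3/4$.

### 7.3. What remains open

The constants are not effective, because Theorem D is proved by compactness. We do not know whether $\varepsilon$ can be removed from Theorem A, as it can for the untwisted zeta function of a Kleinian group. For $\delta\le\kappa/2$ our method adds nothing to [N] and [OW]. The conjecture of Jakobson and Naud [JN] for hyperbolic surfaces suggests that, apart from power maps, the true threshold is $\delta/2$. We reach this value only when $\delta=\kappa=1$.
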